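\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{condtn}[thm]{Condition}
\newtheorem*{question}{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\LF}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Round points of the $\sigma_k^\alpha$-curvature flow]
{Convergence to round points under the $\sigma_k^{\alpha}$-curvature flow
with $\frac1k<\alpha<1$}
\author{Claude}
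\date{Autonomous unpublished manuscript}


\begin{abstract}
We carry the test function and the key inequality used by Gao--Li--Ma for
self-similar solutions over to the flow itself, and combine them with the Harnack
inequality. We show that every closed strictly convex hypersurface in $\R^{n+1}$,
$n\geq3$, contracts to a round point under the flow by the power $\sigma_2^\alpha$
of its scalar curvature, for every $\frac12<\alpha<1$. This confirms a conjecture of
Alessandroni--Sinestrari for these powers. The same holds for $\sigma_k^\alpha$ and
every $\frac1k<\alpha<1$ when $n\geq k^4$. No pinching or symmetry is assumed. Both
results follow from a monotonicity formula which extends the one found by
Luo--Wei--Zhang--Zhou for $\alpha=1$.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

Let $M_0$ be a smooth, closed, strictly convex hypersurface in $\R^{n+1}$, $n\geq2$,
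and let $M_t=X(M,t)$, $0\leq t<T$, be the maximal solution of
\begin{equation}\label{flow}
X_t=-F\nu,\qquad F=\binom nk^{-\alpha}\sigma_k^\alpha,
\end{equation}
starting from $M_0$. Here $\nu$ is the outer unit normal, $\alpha>0$, and $\sigma_k$
is the $k$-th elementary symmetric function of the principal curvatures. The binomial
factor only fixes the unit of time. We write $\beta=k\alpha$ for the degree of $F$.

The hypersurfaces $M_t$ remain strictly convex and shrink to a point $x_0$ at the
finite time $T$ \cite{GHL}. The round solution which disappears at that time has radius
\begin{equation}\label{ell}
\ell(t)=\big((1+\beta)(T-t)\big)^{\frac1{1+\beta}}.
\end{equation}
We say that $M_0$ \emph{contracts to a round point} if $(M_t-x_0)/\ell(t)$ converges
smoothly to the unit sphere as $t\to T$.

Gao--Li--Ma \cite{GLM} proved that, for $k\leq n-1$ and $\alpha\geq\frac1k$, closed
strictly convex self-similar solutions of \eqref{flow} are spheres. This identifies
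the only possible self-similar limit, but does not show that the flow has one.
Convergence is known at both ends of the interval $[\frac1k,1]$.

\begin{thm}[Huisken \cite{Hu}, Chow \cite{Ch1,Ch2}, Andrews \cite{An94,An07}]\label{deg1}
If $1\leq k\leq n$ and $\alpha=\frac1k$, then every $M_0$ contracts to a round point.
\end{thm}

\begin{thm}[Luo--Wei--Zhang--Zhou \cite{LWZZ}]\label{pow1}
If $2\leq k\leq n-1$ and $\alpha=1$, then every $M_0$ contracts to a round point.
\end{thm}

\begin{remark}
For $k=n$, convergence holds for all $\alpha>\frac1{n+2}$ by the work of Guan--Ni
\cite{GN}, Andrews--Guan--Ni \cite{AGN}, Choi--Daskalopoulos \cite{CD} and
Brendle--Choi--Daskalopoulos \cite{BCD}. The case $k=n=2$, $\frac12\leq\alpha\leq1$ was
settled earlier by Andrews \cite{An99} and Andrews--Chen \cite{AC}. For $k<n$ and
$\alpha>\frac1k$ there are results for sufficiently pinched hypersurfaces by Schulze
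\cite{Sch}, Alessandroni--Sinestrari \cite{AS} and Andrews--McCoy \cite{AM}, and for
axially symmetric ones by Li--Wang--Wu \cite{LWW}. Alessandroni and Sinestrari treated
$\sigma_2^\alpha$ with $\alpha>\frac12$, and conjectured that their pinching hypothesis
is unnecessary.
\end{remark}

Theorems \ref{deg1} and \ref{pow1} leave the whole interval between them open.

\begin{question}
Let $2\leq k\leq n-1$ and $\frac1k<\alpha<1$. Does every closed strictly convex
hypersurface contract to a round point under \eqref{flow}?
\end{question}

We answer this for the scalar curvature in every dimension, and for each other $k$ in
all but finitely many dimensions.

\begin{thm}\label{mainthm}
Suppose that $k=2$ and $n\geq3$, or $k=3$ and $n\geq9$, or $k\geq4$ and $n\geq k^4$.
Then, for every $\frac1k<\alpha<1$, every smooth closed strictly convex hypersurface in
$\R^{n+1}$ contracts to a round point under \eqref{flow}.
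\end{thm}

\begin{remark}
Together with the results above, Theorem \ref{mainthm} proves the conjecture of
\cite{AS} for $\frac12<\alpha\leq1$ in all dimensions. We do not treat $\alpha>1$. For
$k\geq3$, in the dimensions excluded from Theorem \ref{mainthm}, we obtain only the
powers allowed by Condition \ref{condtn} below.
\end{remark}

The proof works under an explicit numerical condition on $(n,k,\alpha)$. Set
\begin{equation}\label{consts}
\theta=\frac1\alpha-1,\qquad q=\frac{n-\beta}{\beta-1},\qquad a=\frac{kn\theta}{q},\qquad
\Lambda=\frac85a+\frac14a^2+\frac{kn\theta^2}{4(q-1)}.
\end{equation}

\begin{condtn}\label{condtn}
We have $2\leq k\leq n-1$, $\frac1k<\alpha<1$ and $q>1$, and at least one of the
following holds:
\begin{itemize}
\item[i)] $\beta(\Lambda+2)<2n-k$;
\item[ii)] $k=2$ and $\beta\Lambda<2$;
\item[iii)] $n\geq8k$ and $4\Lambda\leq n$.
\end{itemize}
\end{condtn}

\begin{thma}
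Under Condition \ref{condtn}, every smooth closed strictly convex hypersurface in
$\R^{n+1}$ contracts to a round point under \eqref{flow}.
\end{thma}

\begin{remark}
For any $2\leq k\leq n-1$, we have $q\to\infty$ and $\Lambda\to0$ as
$\alpha\to\frac1k$, so i) holds for $\alpha$ near $\frac1k$. If $n\geq2k$, it also holds
for $\alpha$ near $1$. These intervals do not depend on $M_0$.
\end{remark}

Let $b$ be the inverse of the Weingarten map. The classification in \cite{GLM}, which
follows \cite{CD,BCD}, rests on the test function
$F\tr b-\frac{n(\beta-1)}{2\beta}|X|^2$. Its gradient terms are controlled by a \emph{key
inequality}, the convexity of $\log\sigma_k(e^A)$ in the symmetric matrix $A$. The term
$|X|^2$ is effective there because of the self-similar equation. We drop it and consider
\begin{equation}\label{ZE}
Z=F\tr b,\qquad \E(t)=\int_{M_t}Z^qF\,d\mu .
\end{equation}
The choice of $q$ makes $\E$ scale invariant. In the next statement, $\nabla$ is the
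gradient on $\Sn$ in the Gauss map parametrization.

\begin{thmb}
Under Condition \ref{condtn}, there is $c=c(n,k,\alpha)>0$ such that, for $0<t<T$,
\begin{equation}\label{mono}
\frac{d\E}{dt}\leq\frac{k-\beta}{(1+\beta)t}\,\E-c\int_{M_t}Z^{q-1}F\,|\nabla F|^2\,d\mu .
\end{equation}
\end{thmb}

For $\alpha=1$, $\E$ is a multiple of the entropy introduced in \cite{LWZZ}, which is the
work closest to ours. From that paper we take the idea of integrating a power of $Z$, the
use of the Codazzi symmetry in the evolution of $\tr b$, and the scheme that leads from
the dissipation to convergence. For $k=n$, the integral of $F\,d\mu$ appears in Andrews
\cite{AnE}.

When $\alpha<1$, the derivative of $\E$ contains an additional term, a positive multiple
of $|\nabla\log F|^2$. The key inequality does not dominate it where the principal
curvatures are very unequal. Our new step is to cancel it there with the Harnack
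inequality, integrated against the weight $1-\omega$, where
\begin{equation}\label{omega}
\omega=\min\Big\{1,\ \frac{kn}{\lambda_{\max}\tr b}\Big\}
\end{equation}
and $\lambda_{\max}$ is the largest principal curvature. The weight vanishes near umbilic
points, where the Harnack inequality is far from an equality. The errors caused by
$\omega$ and $\nabla\omega$ turn out to be of the size that the key inequality can absorb.

Section \ref{Sec:Prop} contains the algebraic estimates for $\sigma_k$ and $\omega$. The
evolution equations and the derivative of $\E$ are computed in Section \ref{Sec:Formulas}.
In Section \ref{Sec:Gradient} we estimate the gradient terms and prove Theorem B. Theorem A
is proved in Section \ref{Sec:ThmA}, and Theorem \ref{mainthm} in Section \ref{Sec:Main}.

\section{Some properties of $\sigma_k$ and of the weight}
\label{Sec:Prop}

From now on $2\leq k\leq n-1$ and $1<\beta<k$. The principal curvatures are
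$0<\lambda_1\leq\dots\leq\lambda_n$. We write
\[
r_i=\lambda_i^{-1},\qquad s=\tr b=\sum_ir_i,\qquad H=\sum_i\lambda_i,\qquad m=n-k .
\]
Thus $r_n$ is the smallest radius and $\omega=\min\{1,kn\,r_n/s\}$. As usual,
$\sigma_{l;i}$ and $\sigma_{l;ij}$ denote $\sigma_l(\lambda)$ with the indicated variables
set to zero. Define
\[
p_i=\frac{\lambda_i\sigma_{k-1;i}}{\sigma_k},\qquad
\Sigma=\frac{(k+1)\sigma_{k+1}}{\sigma_k},\qquad \rho_{ij}=\frac{r_j}{r_i},
\]
and, for $j\neq i$,
\[
\eps_{ij}=\frac{\sigma_{k-1;ij}}{\sigma_{k-1;i}},\qquad
w_{ij}=\frac{\eps_{ij}}{\rho_{ij}},\qquad B_{ij}=1+\eps_{ij}+w_{ij}.
\]

\begin{prop}\label{sigprop}
We have $0<p_i\leq1$, $0<\eps_{ij}\leq1$ and
\begin{gather}
\sum_ip_i=k,\qquad \sum_ip_i\lambda_i=H-\Sigma,\qquad \sum_{j\neq i}\eps_{ij}=n-k,\label{id1}\\
p_j=p_i(1-\eps_{ij}+w_{ij})\qquad(j\neq i).\label{id2}
\end{gather}
\end{prop}

\begin{proof}
The bounds and \eqref{id1} are standard. For \eqref{id2}, write
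$\sigma_kp_j=\lambda_j\sigma_{k-1;ij}+\lambda_i\lambda_j\sigma_{k-2;ij}$. The first term is
$\sigma_kp_iw_{ij}$ and the second is $\sigma_kp_i(1-\eps_{ij})$.
\end{proof}

We need the key inequality of \cite{GLM}, which goes back to Guan--Ma \cite{GM}, in terms
of the radii and with the off-diagonal terms written out.

\begin{lem}\label{key}
Let $\phi(b)=\log\sigma_k(b^{-1})$. At $b=\operatorname{diag}(r_1,\dots,r_n)$, for every
symmetric matrix $V$,
\[
\ddot\phi(V,V)\geq\sum_jp_j\frac{V_{jj}^2}{r_j^2}
+\sum_{i\neq j}p_i(1+w_{ij})\frac{V_{ij}^2}{r_ir_j},
\]
and $p_i(1+w_{ij})$ is symmetric in $i,j$. In particular, $F$ is a convex function of $b$.
\end{lem}

\begin{proof}
Regard $\phi$ also as a function of $r$, so that $\phi_i=-p_i/r_i$. By
\cite[Theorem 5.1]{An07},
\[
\ddot\phi(V,V)=\sum_{i,j}\phi_{ij}V_{ii}V_{jj}
+\sum_{i\neq j}\frac{\phi_i-\phi_j}{r_i-r_j}V_{ij}^2,
\]
where the quotients extend continuously to $r_i=r_j$. The function
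$y\mapsto\log\sigma_k(e^{y_1},\dots,e^{y_n})$ is the logarithm of a sum of exponentials of
linear functions, hence convex, and its gradient is $(p_j)$. Differentiating it twice along
$y_j(t)=-\log(r_j+tV_{jj})$ shows that the first sum is at least
$\sum_jp_jV_{jj}^2/r_j^2$. By \eqref{id2} and $\eps_{ij}=\rho_{ij}w_{ij}$,
\[
r_ir_j\frac{\phi_i-\phi_j}{r_i-r_j}=\frac{p_j-\rho_{ij}p_i}{1-\rho_{ij}}=p_i(1+w_{ij}).
\]
Finally, $F$ is a positive multiple of $e^{\alpha\phi}$.
\end{proof}

The following quantity will measure the good gradient terms in the direction $i$:
\begin{equation}\label{Theta}
\Theta_i=\frac1{\alpha p_i}+\sum_{j\neq i}\frac{2\rho_{ij}B_{ij}}{2\rho_{ij}+B_{ij}}.
\end{equation}

\begin{lem}\label{thetabd}
For every $i$,
\begin{itemize}
\item[i)] $\Theta_i\geq(2n-k)/\beta$;
\item[ii)] $\Theta_i\geq2+2/\beta$ if $k=2$;
\item[iii)] $\Theta_i\geq\frac23(n-1)\rho_{in}$.
\end{itemize}
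\end{lem}

\begin{proof}
Fix $i$ and omit it from the double indices. The function $xy/(x+y)$ is increasing in
$x,y>0$. Since $\rho_j\geq\rho_n$, $\rho_n\leq1$ and $B_j\geq1$, each term of the sum in
\eqref{Theta} is at least $2\rho_n/(2\rho_n+1)\geq\frac23\rho_n$. This proves iii).

Next, $2\rho_j=2\eps_j/w_j$ and $B_j\geq\eps_j(2+w_j)$. Hence
\[
\frac{2\rho_jB_j}{2\rho_j+B_j}\geq\eps_j\frac{4+2w_j}{2+2w_j+w_j^2}\geq\eps_j(2-w_j)_+,
\]
because $(2-w)(2+2w+w^2)=4+2w-w^3$. Summing \eqref{id2} over $j$ and using \eqref{id1}
gives $k/p_i=k+\sum_{j\neq i}w_j$. Therefore
\begin{equation}\label{theta2}
\Theta_i\geq\frac k\beta+\sum_{j\neq i}\Big(\frac{w_j}\beta+\eps_j(2-w_j)_+\Big).
\end{equation}
As $\eps_j\leq1<\beta$, each summand is at least $2\eps_j/\beta$, and i) follows from
\eqref{id1}.

Now let $k=2$, so that $\beta<2$. For $n\geq4$, i) gives
$\Theta_i\geq6/\beta\geq2+2/\beta$. For $n=3$, let $j,l$ be the other two indices. Then
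$\eps_j+\eps_l=1$, and $w_j$ and $w_l$ both equal
$w=\lambda_j\lambda_l/(\lambda_i(\lambda_j+\lambda_l))$. By \eqref{theta2},
\[
\Theta_i\geq\frac2\beta+\frac{2w}\beta+2-w\geq2+\frac2\beta .\qedhere
\]
\end{proof}

The next lemma handles the terms without derivatives, and explains the constant $kn$ in
\eqref{omega}.

\begin{lem}\label{zero}
We have
\[
\Sigma+(1-\alpha)\,\omega\,(H-\Sigma)\geq\frac{n(n-\beta)}s .
\]
\end{lem}

\begin{proof}
Note that $\Sigma=(k+1)\sigma_{m-1}(r)/\sigma_m(r)$, and that $\sigma_m/\sigma_{m-1}$ is
concave on the positive cone \cite{ML}. Hence replacing some of the radii by their
arithmetic mean does not increase $\Sigma$. It does not increase $H$ either. Averaging all
the radii gives $s\Sigma\geq nm$ and $sH\geq n^2$. If $\omega=1$, we conclude that
\[
s\big(\alpha\Sigma+(1-\alpha)H\big)\geq\alpha nm+(1-\alpha)n^2=n(n-\beta).
\]

Suppose that $\omega<1$, that is, $s>knr_n$. With $H'=H-\lambda_n$, the claim reads
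\begin{equation}\label{zero2}
s\Sigma-nm\geq(k-\beta)\,n\,r_n\,(\Sigma-H').
\end{equation}
For fixed $s$ and $r_n$, the left side minus the right side is increasing in $\Sigma$ and
in $H'$. So we may average $r_1,\dots,r_{n-1}$ and, after scaling, assume that
$r=(1,\dots,1,x)$. Then $s=n-1+x$, $H'=n-1$ and
\[
\Sigma=\frac{m\big(k+1+(m-1)x\big)}{k+mx}.
\]
With $d=m-k(k-1)$, this gives
\[
s\Sigma-nm=\frac{m(m-1)(1-x)^2}{k+mx},\qquad \Sigma-H'=\frac{d-mkx}{k+mx}.
\]
If $d\leq mkx$, then \eqref{zero2} is clear. Otherwise $0<d\leq m-k$ and $x<\frac12$. Since
$nd\leq(m+k)(m-k)\leq m^2$ and $d\leq m-1$,
\[
(k-\beta)\,n\,x(d-mkx)\leq\frac{nd^2}{4m}\leq\frac{m(m-1)}4\leq m(m-1)(1-x)^2 .\qedhere
\]
\end{proof}

\section{Fundamental formulas along the flow}
\label{Sec:Formulas}

We parametrize $M_t$ by the inverse Gauss map and denote its support function by $h(x,t)$,
$x\in\Sn$. Covariant derivatives are taken on $\Sn$ in an orthonormal frame, and time
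derivatives at fixed $x$. Then
\[
b_{ij}=\nabla_i\nabla_jh+h\delta_{ij},\qquad d\mu=\det b\,dx,\qquad h_t=-F,
\]
and $\nabla b$ is totally symmetric. We use two known results.

\begin{prop}\label{known}
\begin{itemize}
\item[i)] \textup{(\cite[Theorem 1.1 and Remark 5.1(2)]{GHL}.)} The flow \eqref{flow} has a
smooth strictly convex solution on a finite maximal interval $[0,T)$, and $M_t$ shrinks to
a point as $t\to T$.
\item[ii)] \textup{(\cite[Theorem 5.6]{AnH}; see also \cite{AMZ}.)} For $0<t<T$,
\begin{equation}\label{harnack}
\partial_t\log F\geq-\frac{\beta}{(1+\beta)t}.
\end{equation}
\end{itemize}
\end{prop}

Part ii) applies because $\sigma_k^{1/k}$ is inverse concave. Let $(A^{ij})=b^{-1}$ and
$G^{ij}=-\partial F/\partial b_{ij}$. Set
\begin{gather*}
\LF=G^{ij}\nabla_i\nabla_j,\qquad
\langle\nabla f,\nabla g\rangle_G=G^{ij}f_ig_j,\qquad \T=\sum_iG^{ii},\\
\D=\sum_l\ddot F(\nabla_lb,\nabla_lb),
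\end{gather*}
where $f_i=\nabla_if$ and $\ddot F$ is the Hessian of $F$ with respect to $b$. Where $b$ is
diagonal, so is $G$, and
\begin{equation}\label{Gii}
G^{ii}=\frac{\alpha Fp_i}{r_i},\qquad \T=\alpha F(H-\Sigma),\qquad G^{ij}b_{ij}=\beta F.
\end{equation}
Finally, put
\[
u=\log F,\qquad v=\log s,\qquad z=u+v=\log Z,\qquad \psi=u+qz,
\]
so that $\E=\int e^\psi d\mu$. All integrals are over $\Sn$.

\begin{prop}\label{beqn}
For every Lipschitz function $\chi$ and every smooth function $f$ on $\Sn$,
\begin{align}
(\partial_t-\LF)u&=|\nabla u|_G^2+\T,\label{equ}\\
(\partial_t-\LF)v&=|\nabla v|_G^2-\T+\frac{n(\beta-1)F-\D}{s},\label{eqv}\\
\int\chi\,\partial_t(\det b)\,dx&=\int\big(FA^{ij}u_i\chi_j-\chi FH\big)\,d\mu,\label{eqmu}\\
\int\chi\,\LF f\,d\mu&=-\int\Big(\langle\nabla\chi,\nabla f\rangle_G
+\chi FA^{ij}u_if_j-\theta\chi\langle\nabla u,\nabla f\rangle_G\Big)d\mu.\label{ibp}
\end{align}
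\end{prop}

\begin{proof}
Since $\partial_tb_{ij}=-\nabla_i\nabla_jF-F\delta_{ij}$, we have $F_t=\LF F+\T F$, which is
\eqref{equ}. The Codazzi equation on $\Sn$ gives
$\Delta b_{ij}=\nabla_i\nabla_js+nb_{ij}-s\delta_{ij}$. Hence
\[
\Delta F=-G^{ij}\Delta b_{ij}+\D=-\LF s-n\beta F+\T s+\D,
\]
and \eqref{eqv} follows from $s_t=-\Delta F-nF$.

The tensors $\sigma_l^{ij}=\partial\sigma_l(b)/\partial b_{ij}$ are divergence free, and
$\sigma_n^{ij}=(\det b)A^{ij}$. So \eqref{eqmu} follows from one integration by parts.
Next, $F$ is a constant multiple of $(\sigma_m(b)/\det b)^\alpha$, and therefore
\[
(\det b)\,G^{ij}=\alpha F\sigma_n^{ij}-\alpha\frac{F\det b}{\sigma_m(b)}\,\sigma_m^{ij}.
\]
Here $F\det b/\sigma_m(b)$ is a constant multiple of $F^{-\theta}$. Using
$\alpha(1+\theta)=1$, we find
\[
\nabla_i\big((\det b)\,G^{ij}\big)=(\det b)\big(FA^{ij}-\theta G^{ij}\big)u_i,
\]
which gives \eqref{ibp}.
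\end{proof}

The weight $\omega$ is Lipschitz on $\Sn$ at each time, so it may be used in \eqref{ibp}.

\begin{lem}\label{dE}
We have
\[
\frac{d\E}{dt}+\theta\int(1-\omega)\,u_t\,e^\psi d\mu\leq\int J\,e^\psi d\mu,
\]
where
\[
J=-q(q+1)|\nabla z|_G^2+2q|\nabla v|_G^2-\frac{q\D}s
+\theta\langle\nabla u,\ \omega\nabla\psi+\nabla\omega\rangle_G .
\]
\end{lem}

\begin{proof}
Apply \eqref{eqmu} and \eqref{ibp} with $\chi=e^\psi$ and $f=\psi$. The terms containing
$A^{ij}$ cancel, and
\[
\frac{d\E}{dt}=\int\Big((\partial_t-\LF)\psi-|\nabla\psi|_G^2
+\theta\langle\nabla u,\nabla\psi\rangle_G-FH\Big)e^\psi d\mu .
\]
We have $\psi=(q+1)u+qv$, $q(\beta-1)=n-\beta$ and
\[
(q+1)|\nabla u|_G^2+q|\nabla v|_G^2-|\nabla\psi|_G^2=-q(q+1)|\nabla z|_G^2+2q|\nabla v|_G^2 .
\]
So \eqref{equ} and \eqref{eqv} give
\begin{equation}\label{dE1}
\begin{aligned}
\frac{d\E}{dt}=\int\Big(&-q(q+1)|\nabla z|_G^2+2q|\nabla v|_G^2-\frac{q\D}s
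+\theta\langle\nabla u,\nabla\psi\rangle_G\\
&+\T-FH+\frac{n(n-\beta)F}s\Big)e^\psi d\mu .
\end{aligned}
\end{equation}

Now use \eqref{equ}, and \eqref{ibp} with $\chi=(1-\omega)e^\psi$ and $f=u$. By \eqref{Gii}
and $p_i\leq1$, we have $(1+\theta)|\nabla u|_G^2\leq FA^{ij}u_iu_j$. Hence
\begin{equation}\label{dE2}
\int(1-\omega)u_t\,e^\psi d\mu\leq\int\Big((1-\omega)\big(\T-\langle\nabla u,\nabla\psi\rangle_G\big)
+\langle\nabla u,\nabla\omega\rangle_G\Big)e^\psi d\mu .
\end{equation}
Add $\theta$ times \eqref{dE2} to \eqref{dE1}. The gradient terms add up to $J$. By
\eqref{Gii}, the others add up to
\[
F\Big(\frac{n(n-\beta)}s-\Sigma-(1-\alpha)\,\omega\,(H-\Sigma)\Big),
\]
which is nonpositive by Lemma \ref{zero}.
\end{proof}

\section{Analysis of the gradient terms}
\label{Sec:Gradient}

Fix a point, and a frame in which $b=\operatorname{diag}(r_1,\dots,r_n)$ at that point. Set
\[
Y_{ij}=\frac{\nabla_ib_{jj}}{r_j},\qquad \eta_{ij}=Y_{ij}+u_i,\qquad
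S_i=\frac s{r_i}=\sum_j\rho_{ij},\qquad t_{ij}=\frac{B_{ij}}{2\rho_{ij}+B_{ij}},
\]
the last for $j\neq i$. There is no summation convention in this section. By \eqref{Gii},
\begin{equation}\label{Gnorm}
\langle\nabla f,\nabla g\rangle_G=\frac{\alpha F}s\sum_ip_iS_if_ig_i .
\end{equation}

\begin{lem}\label{codazzi}
We have
\[
\frac\D s-2|\nabla v|_G^2+2|\nabla z|_G^2\geq
\frac{\alpha F}s\sum_ip_i\big((\Theta_i-2)u_i^2+R_i\big),
\]
where
\[
R_i=(\eta_{ii}+u_i)^2+\sum_{j\neq i}(2\rho_{ij}+B_{ij})(\eta_{ij}-t_{ij}u_i)^2 .
\]
\end{lem}

\begin{proof}
We have $\ddot F(\nabla_jb,\nabla_jb)=F\big(u_j^2+\alpha\ddot\phi(\nabla_jb,\nabla_jb)\big)$.
Apply Lemma \ref{key} to $V=\nabla_jb$. Of the off-diagonal entries keep only those in
positions $(i,j)$ and $(j,i)$, which equal $r_jY_{ij}$ by the Codazzi equation. Summing
over $j$ and regrouping, we get
\[
\D\geq F\sum_i\Big(u_i^2+\alpha\sum_jp_jY_{ij}^2
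+2\alpha p_i\sum_{j\neq i}(\rho_{ij}+\eps_{ij})Y_{ij}^2\Big).
\]
By \eqref{id2} and $\rho_{ii}=1$, the right side equals
\[
\alpha F\sum_ip_i\Big(\frac{u_i^2}{\alpha p_i}-Y_{ii}^2+\sum_{j\neq i}B_{ij}Y_{ij}^2
+2\sum_j\rho_{ij}Y_{ij}^2\Big).
\]
Since $\sum_j\rho_{ij}Y_{ij}=S_iv_i$, we have
\[
\sum_j\rho_{ij}Y_{ij}^2=\sum_j\rho_{ij}\eta_{ij}^2+S_i(v_i^2-z_i^2).
\]
The lemma now follows from \eqref{Gnorm}, \eqref{Theta} and the identities
\begin{align*}
2\eta_{ii}^2-Y_{ii}^2&=(\eta_{ii}+u_i)^2-2u_i^2,\\
2\rho_{ij}\eta_{ij}^2+B_{ij}Y_{ij}^2&=(2\rho_{ij}+B_{ij})(\eta_{ij}-t_{ij}u_i)^2
+\frac{2\rho_{ij}B_{ij}}{2\rho_{ij}+B_{ij}}u_i^2 .\qedhere
\end{align*}
\end{proof}

Next we estimate the error caused by the weight. Recall the constants \eqref{consts}.

\begin{lem}\label{error}
Suppose that $q>1$ and that $\omega$ is differentiable at the given point. For each $i$,
the quantity $N_i=\frac\theta qS_iu_i(\omega\psi_i+\omega_i)$ satisfies
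\[
N_i\leq R_i+(q-1)S_iz_i^2+\min\{1,\tfrac54\rho_{in}\}\,\Lambda\,u_i^2 .
\]
\end{lem}

\begin{proof}
Write $\rho=\rho_{in}\leq1$ and $a'=\frac{kn\theta^2}{4(q-1)}$. Thus
$\Lambda=\frac85a+\frac14a^2+a'$ and $\rho\leq\min\{1,\frac54\rho\}$.

Suppose first that $\omega=1$. Then $S_i\leq kn\rho$, and $\omega_i=0$ because $\omega$
attains its maximum. By Young's inequality,
\[
N_i=\frac\theta qS_iu_i^2+\theta S_iu_iz_i\leq(q-1)S_iz_i^2+\rho(a+a')u_i^2,
\]
which suffices.

Now suppose that $\omega<1$. Near the point, $\omega=knr_n/s$, so $r_n$ is differentiable
at the point. Extend $e_n$ by radial parallel transport. The smooth function $b(e_n,e_n)$
touches $r_n$ from above, and hence $\nabla_ir_n=\nabla_ib_{nn}$, whatever the multiplicity
of $r_n$. It follows that $\omega_i=\omega(\eta_{in}-z_i)$. Since $\omega S_i=kn\rho$,
\begin{equation}\label{Ni}
N_i=a\rho\,u_i(u_i+\eta_{in})+(q-1)a\rho\,u_iz_i .
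\end{equation}
The last term is at most
\[
(q-1)S_iz_i^2+\frac{(q-1)a^2\rho^2}{4S_i}u_i^2\leq(q-1)S_iz_i^2+\rho a'u_i^2,
\]
where we used $S_i\geq kn\rho$ and $(q-1)/q^2\leq1/(q-1)$.

If $i=n$, then $\rho=1$ and the first term of \eqref{Ni} is at most
$(\eta_{ii}+u_i)^2+\frac14a^2u_i^2$. If $i\neq n$, it equals
\[
a\rho(1+t_{in})u_i^2+a\rho\,u_i(\eta_{in}-t_{in}u_i)
\leq R_i+\Big(a\rho(1+t_{in})+\frac{a^2\rho^2}{4(2\rho+B_{in})}\Big)u_i^2 .
\]
The last fraction is at most $\frac14a^2\rho$. From $B_{in}\leq2+1/\rho$ and $\rho\leq1$ we get
\[
\rho\,t_{in}\leq\frac{\rho(2\rho+1)}{2\rho^2+2\rho+1}\leq\frac35 .
\]
As $t_{in}\leq1$ as well, $\rho(1+t_{in})\leq\frac85\min\{1,\frac54\rho\}$. Adding these
bounds proves the lemma.
\end{proof}

\begin{lem}\label{margin}
Under Condition \ref{condtn}, there is $c_0=c_0(n,k,\alpha)>0$ such that, for all positive
principal curvatures and all $i$,
\[
\Theta_i-2-\min\{1,\tfrac54\rho_{in}\}\Lambda\geq c_0\Theta_i .
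\]
\end{lem}

\begin{proof}
In cases i) and ii), the corresponding part of Lemma \ref{thetabd} gives a constant
$\Theta_*>2+\Lambda$ with $\Theta_i\geq\Theta_*$. We take $c_0=1-(2+\Lambda)/\Theta_*$. In
case iii) we have $n\geq16$, so Lemma \ref{thetabd} iii) gives
\[
\tfrac54\rho_{in}\Lambda\leq\tfrac5{16}n\rho_{in}\leq\tfrac13(n-1)\rho_{in}\leq\tfrac12\Theta_i .
\]
Moreover, $\Theta_i\geq15$ by Lemma \ref{thetabd} i). We take $c_0=\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{Gnorm} and Lemmas \ref{codazzi}, \ref{error} and \ref{margin}, at almost every point
\begin{align*}
J&\leq-\frac{q\alpha F}s\sum_ip_i\Big((\Theta_i-2)u_i^2+R_i+(q-1)S_iz_i^2-N_i\Big)\\
&\leq-\frac{c_0qF}s\sum_i\alpha p_i\Theta_iu_i^2\leq-c_0q\,\frac{|\nabla F|^2}Z .
\end{align*}
The last step uses $\alpha p_i\Theta_i\geq1$. Since $\theta>0$ and $0\leq1-\omega\leq1$, the
Harnack inequality \eqref{harnack} gives
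\[
\theta\int(1-\omega)u_t\,e^\psi d\mu\geq-\frac{\theta\beta}{(1+\beta)t}\,\E .
\]
As $\theta\beta=k-\beta$, Lemma \ref{dE} yields \eqref{mono} with $c=c_0q$.
\end{proof}

\section{Proof of Theorem A}
\label{Sec:ThmA}

We adapt the scheme of \cite{LWZZ}. Assume Condition \ref{condtn}, place the origin at the
extinction point, and let $\Omega_t$ be the body enclosed by $M_t$. In this section
$t\geq T/2$, and $c,C$ are positive constants depending only on $M_0,n,k,\alpha$. Theorem B
gives
\begin{equation}\label{bounds}
\E(t)\leq C,\qquad \int_{T/2}^T\!\int Z^{q-1}F|\nabla F|^2\,d\mu\,dt\leq C .
\end{equation}
By \eqref{harnack}, we also have
\begin{equation}\label{harnack2}
F(x,t_1)\leq2F(x,t_2)\qquad(T/2\leq t_1\leq t_2<T).
\end{equation}

Maclaurin's inequality between $\sigma_k$ and $\sigma_{n-1}=s/\det b$ reads
$F\geq(s/(n\det b))^{\beta/(n-1)}$. Since $q+1=(n-1)/(\beta-1)$, it implies
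\begin{equation}\label{density}
Z^qF\det b\geq c\Big(\frac{s^n}{\det b}\Big)^{\frac1{\beta-1}}\geq c .
\end{equation}

\begin{lem}\label{diam}
We have $\diam\Omega_t\leq C\ell(t)$.
\end{lem}

\begin{proof}
By H\"older's inequality, \eqref{bounds} and \eqref{density},
\[
\int s\,dx\leq C\Big(\int(\det b)^{\frac1{n+1-\beta}}dx\Big)^{\frac{n+1-\beta}n}
\leq C\Big(\int(\det b)^{\frac{n+1}{n+2}}dx\Big)^{\frac{n+2}{n(n+1)}} ,
\]
where we used $n+1-\beta>2$. The affine isoperimetric inequality
\cite[Section 10.5]{Schn} states that the last integral is at most
$C(n)|\Omega_t|^{n/(n+2)}$. Also $\int s\,dx=n\int h\,dx\geq c\diam\Omega_t$. Hence
$(\diam\Omega_t)^{n+1}\leq C|\Omega_t|$.

The volume of a convex body is at most its inradius times its surface area. Comparison
with a shrinking sphere shows that the inradius of $\Omega_t$ is at most $\ell(t)$. So
$|\Omega_t|\leq C\ell(t)(\diam\Omega_t)^n$, and the lemma follows.
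\end{proof}

\begin{lem}\label{upper}
We have $F\leq C\ell^{-\beta}$ and $Z\leq C\ell^{1-\beta}$.
\end{lem}

\begin{proof}
By the choice of origin,
\begin{equation}\label{hint}
h(x,t)=\int_t^TF(x,t')\,dt' .
\end{equation}
So \eqref{harnack2} and Lemma \ref{diam} give $F\leq2h/(T-t)\leq C\ell^{-\beta}$.

At a spatial maximum of $Z$ we have $\nabla u=-\nabla v$ and $\LF z\leq0$. Lemma
\ref{margin} shows that $\Theta_i\geq2$, so Lemma \ref{codazzi} gives
$\D/s\geq2|\nabla v|_G^2$ at this point. Adding \eqref{equ} and \eqref{eqv}, we obtain there
\[
Z_t\leq n(\beta-1)F^2\leq C\ell^{-2\beta}.
\]
Since $dt=-\ell^\beta d\ell$ and $\beta>1$, integration gives the second bound.
\end{proof}

Now set $\tau=-\log\ell$, $\tilde h=h/\ell$ and $\tilde F=\ell^\beta F$. Then
$d\tau=\ell^{-1-\beta}dt$ and
\begin{equation}\label{normalized}
\tilde h_\tau=\tilde h-F\big(\nabla^2\tilde h+\tilde hI\big)=\tilde h-\tilde F .
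\end{equation}

\begin{lem}\label{C0}
As $\tau\to\infty$, $\tilde h\to1$ uniformly on $\Sn$.
\end{lem}

\begin{proof}
By \eqref{density} and Lemma \ref{upper}, $Z^{q-1}F\det b\geq c\ell^{\beta-1}$. So
\eqref{bounds} gives
\[
\int^\infty\!\!\int|\nabla\tilde F|^2\,dx\,d\tau<\infty .
\]
In the new variables, \eqref{hint} reads
$\tilde h(\cdot,\tau)=\int_\tau^\infty e^{\tau-\tau'}\tilde F(\cdot,\tau')\,d\tau'$. Let
$\bar h(\tau)$ be the mean value of $\tilde h$. Jensen's inequality and the Poincar\'e
inequality on $\Sn$ give
\[
\int|\tilde h-\bar h|^2dx\leq C\int_\tau^\infty\!\!\int|\nabla\tilde F|^2\,dx\,d\tau'\longrightarrow0 .
\]
By Lemma \ref{diam}, the support functions $\tilde h$ are uniformly Lipschitz. Hence their
oscillation tends to zero. Finally, comparison with shrinking spheres centered at the
origin shows that $\min\tilde h\leq1\leq\max\tilde h$.
\end{proof}

\begin{proof}[Proof of Theorem A]
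For $t$ close to $T$, choose $t_1\in[T/2,t)$ with $\ell(t_1)=2\ell(t)$. By Lemma \ref{C0}
and \eqref{harnack2},
\[
\tfrac12\ell(t)\leq h(x,t_1)-h(x,t)\leq2(t-t_1)F(x,t)\leq C\ell(t)^{1+\beta}F(x,t).
\]
Thus $F\geq c\ell^{-\beta}$, and Lemma \ref{upper} gives $s\leq C\ell$. Since
$\sigma_k\geq\lambda_ns^{1-k}$, the upper bound for $F$ gives $\lambda_n\leq C/\ell$. Hence
the eigenvalues of $\nabla^2\tilde h+\tilde hI$ stay in a compact subset of $(0,\infty)$.

Equation \eqref{normalized} is therefore uniformly parabolic, and it is concave in the
Hessian by Lemma \ref{key}. Krylov's estimate \cite{Kr} and the Schauder estimates bound
all derivatives of $\tilde h$ uniformly in $\tau$. By Lemma \ref{C0} and interpolation,
$\tilde h\to1$ in $C^\infty(\Sn)$. So $M_t/\ell(t)$ converges smoothly to the unit sphere.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}
\label{Sec:Main}

It remains to check Condition \ref{condtn}. In all three cases $n\geq2k-1$, so
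$q-1=\frac{n+1-2\beta}{\beta-1}>0$. By \eqref{consts},
\[
a=\frac{kn}{n-\beta}\cdot\frac{(k-\beta)(\beta-1)}\beta,\qquad
\frac{kn\theta^2}{4(q-1)}=\frac a{4\beta}\cdot\frac{(k-\beta)(n-\beta)}{n+1-2\beta}.
\]
In particular, $a$ is decreasing in $n$. The function
$(k-1)(n+1-2\beta)-(k-\beta)(n-\beta)$ is concave in $\beta$, and nonnegative at $\beta=1$
and $\beta=k$. Hence
\begin{equation}\label{Lam}
\beta\Lambda\leq\Big(\frac85+\frac a4\Big)\beta a+\frac{k-1}4\,a .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
\emph{The case $k=2$, $n\geq3$.} Put $e=(2-\beta)(\beta-1)\leq\frac14$. Then
$\beta(3-\beta)=2+e$, so
\[
a\leq\frac{6e}{2+e}\leq\frac23 .
\]
With $y=3-\beta$, we also have
\[
\beta a\leq\frac{6e}{y}=6\Big(3-y-\frac2y\Big)\leq6(3-2\sqrt2)<1.03 .
\]
By \eqref{Lam}, $\beta\Lambda\leq1.03\,(\frac85+\frac16)+\frac16<1.99$. So Condition
\ref{condtn} ii) holds.

\smallskip
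\emph{The case $k=3$, $n\geq9$.} Here
\[
a\leq\frac{27(3-\beta)(\beta-1)}{\beta(9-\beta)}=2-\frac{(5\beta-9)^2}{\beta(9-\beta)}\leq2 .
\]
With $y=\beta-2$, the first inequality also gives $\beta a\leq\frac92(1-y^2)$. By \eqref{Lam},
\[
\beta(\Lambda+2)\leq9.45(1-y^2)+1+4+2y<15\leq2n-k .
\]
So Condition \ref{condtn} i) holds.

\smallskip
\emph{The case $k\geq4$, $n\geq k^4$.} We have
\[
\frac{(k-\beta)(\beta-1)}\beta=k+1-\beta-\frac k\beta\leq k+1-2\sqrt k\leq k-3,
\qquad \frac n{n-\beta}\leq\frac{k^3}{k^3-1}.
\]
Hence $a\leq k(k-2)$. By \eqref{Lam} and $\beta>1$,
\[
4\Lambda\leq a(a+k+6)\leq k(k-2)(k^2-k+6)<k^4\leq n .
\]
So Condition \ref{condtn} iii) holds.

In each case the conclusion follows from Theorem A.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} R. Alessandroni and C. Sinestrari, \emph{Evolution of hypersurfaces by powers
of the scalar curvature}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{9} (2010), 541--571.

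\bibitem{An94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space},
Calc. Var. Partial Differential Equations \textbf{2} (1994), 151--171.

\bibitem{AnE} B. Andrews, \emph{Entropy estimates for evolving hypersurfaces}, Comm. Anal.
Geom. \textbf{2} (1994), 53--64.

\bibitem{AnH} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z.
\textbf{217} (1994), 179--197.

\bibitem{An99} B. Andrews, \emph{Gauss curvature flow: the fate of the rolling stones},
Invent. Math. \textbf{138} (1999), 151--161.

\bibitem{An07} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature
functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem{AC} B. Andrews and X. Chen, \emph{Surfaces moving by powers of Gauss curvature},
Pure Appl. Math. Q. \textbf{8} (2012), 825--834.

\bibitem{AGN} B. Andrews, P. Guan and L. Ni, \emph{Flow by powers of the Gauss curvature},
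Adv. Math. \textbf{299} (2016), 174--201.

\bibitem{AM} B. Andrews and J. McCoy, \emph{Convex hypersurfaces with pinched principal
curvatures and flow of convex hypersurfaces by high powers of curvature}, Trans. Amer. Math.
Soc. \textbf{364} (2012), 3427--3447.

\bibitem{AMZ} B. Andrews, J. McCoy and Y. Zheng, \emph{Contracting convex hypersurfaces by
curvature}, Calc. Var. Partial Differential Equations \textbf{47} (2013), 611--665.

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows
by powers of the Gaussian curvature}, Acta Math. \textbf{219} (2017), 1--16.

\bibitem{CD} K. Choi and P. Daskalopoulos, \emph{Uniqueness of closed self-similar solutions
to the Gauss curvature flow}, arXiv:1609.05487.

\bibitem{Ch1} B. Chow, \emph{Deforming convex hypersurfaces by the $n$th root of the Gaussian
curvature}, J. Differential Geom. \textbf{22} (1985), 117--138.

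\bibitem{Ch2} B. Chow, \emph{Deforming convex hypersurfaces by the square root of the scalar
curvature}, Invent. Math. \textbf{87} (1987), 63--82.

\bibitem{GLM} S. Gao, H. Li and H. Ma, \emph{Uniqueness of closed self-similar solutions to
$\sigma_k^\alpha$-curvature flow}, NoDEA Nonlinear Differential Equations Appl. \textbf{25}
(2018), Paper No. 45.

\bibitem{GHL} P. Guan, J. Huang and J. Liu, \emph{Non-homogeneous fully nonlinear contracting
flows of convex hypersurfaces}, Adv. Nonlinear Stud. \textbf{24} (2024), 141--154.

\bibitem{GM} P. Guan and X.-N. Ma, \emph{The Christoffel--Minkowski problem I: Convexity of
solutions of a Hessian equation}, Invent. Math. \textbf{151} (2003), 553--577.

\bibitem{GN} P. Guan and L. Ni, \emph{Entropy and a convergence theorem for Gauss curvature
flow in high dimension}, J. Eur. Math. Soc. \textbf{19} (2017), 3735--3761.

\bibitem{Hu} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres},
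J. Differential Geom. \textbf{20} (1984), 237--266.

\bibitem{Kr} N. V. Krylov, \emph{Nonlinear elliptic and parabolic equations of the second
order}, Reidel, Dordrecht, 1987.

\bibitem{LWW} H. Li, X. Wang and J. Wu, \emph{Contracting axially symmetric hypersurfaces by
powers of the $\sigma_k$-curvature}, J. Geom. Anal. \textbf{31} (2021), 2656--2702.

\bibitem{LWZZ} T. Luo, Y. Wei, R. Zhang and R. Zhou, \emph{Entropy and round-point
convergence for the $\sigma_k$-curvature flow}, arXiv:2611.03249.

\bibitem{ML} M. Marcus and L. Lopes, \emph{Inequalities for symmetric functions and Hermitian
matrices}, Canad. J. Math. \textbf{9} (1957), 305--312.

\bibitem{Schn} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed.,
Cambridge University Press, Cambridge, 2014.

\bibitem{Sch} F. Schulze, \emph{Convexity estimates for flows by powers of the mean
curvature}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{5} (2006), 261--277.

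\end{thebibliography}

\end{document}
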